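\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\sloppy
\title{Spectral synthesis for weighted Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct weights $w$ on the circle such that the trigonometric system is complete
and minimal in $L^2(w)$, but is not hereditarily complete. In such a space no summation
method recovers all functions from their Fourier series. The weight may belong to every
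Muckenhoupt class $A_p$, $p>2$, and be as smooth as minimality permits. Moreover, every
weight which gives a minimal system, but not a Riesz basis, has a rearrangement for which
synthesis fails with infinite defect. As an application, we find a de Branges--Rovnyak
space in which Taylor series admit no summation method.
\end{abstract}

\maketitle

\section{Introduction and the main results}

The trigonometric system $e_n(x)=e^{2\pi inx}$, $n\in\ZZ$, in a weighted space $L^2(w)$ on
the circle $\TT=\RR/\ZZ$ is one of the basic objects of harmonic analysis. It is also the
standard model of a stationary sequence with spectral density $w$. If $w$ is integrable
and positive almost everywhere, then this system is complete, and, by a theorem of
Kolmogorov \cite{K}, it is minimal exactly when $1/w\in L^1$. Let us call a weight $w$
\emph{admissible} if $w,1/w\in L^1$. In this case $L^2(w)\subset L^1$, the biorthogonal
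system is $\{e_n/w\}_{n\in\ZZ}$, and the biorthogonal expansion of $f\in L^2(w)$ is the usual
Fourier series
\begin{equation}\label{FS}
f\sim\sum_{n\in\ZZ}\widehat f(n)e_n.
\end{equation}

This series determines $f$, but it is not clear how to sum it. Recall that $w\in A_p$ if
$$
\sup_I\Bigl(\frac1{|I|}\int_Iw\Bigr)\Bigl(\frac1{|I|}\int_Iw^{-1/(p-1)}\Bigr)^{p-1}<\infty,
$$
where $I$ runs over all arcs. By the Hunt--Muckenhoupt--Wheeden theorem \cite{HMW}, the
series \eqref{FS} converges in $L^2(w)$ for every $f$ if and only if $w\in A_2$. Passing to the
Abel means does not enlarge this class of weights \cite{R,Mu}. Still, one may hope for a
method adapted to $w$. Any such method, even one depending on $f$, requires that
\begin{equation}\label{HC}
f\in\Span\{\widehat f(n)e_n\}_{n\in\ZZ},\qquad f\in L^2(w).
\end{equation}
If \eqref{HC} holds, the system is said to be \emph{hereditarily complete}, or to admit
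\emph{spectral synthesis}. Given $S\subset\ZZ$, denote by $d(w,S)$ the dimension of the
orthogonal complement in $L^2(w)$ of the \emph{mixed system}
$$
\{e_n\}_{n\in S}\cup\{e_n/w\}_{n\in\ZZ\setminus S}.
$$
Then \eqref{HC} says that the \emph{defect} $d(w,S)$ is zero for every $S$.

Does \eqref{HC} hold for every admissible weight? As far as we know, this question has
remained open. The answer is negative, even for very regular weights.

\begin{theorem}\label{T1}
Let $\omega$ be a concave modulus of continuity such that
\begin{equation}\label{om}
\int_0^1\frac{dt}{\omega(t)}<\infty.
\end{equation}
There exists an admissible weight $w\in\bigcap_{p>2}A_p$ which vanishes at one point only,
satisfies $|w(x)-w(y)|\lesssim\omega(|x-y|)$, and is such that the trigonometric system is not
hereditarily complete in $L^2(w)$.
\end{theorem}

Both regularity statements are sharp. For $w\in A_2$ the series \eqref{FS} converges. If
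the integral in \eqref{om} diverges, then an admissible weight with modulus of continuity
$O(\omega)$ has no zeros, and $\{e_n\}$ is a Riesz basis.

It is natural to ask whether better integrability of $w$ and $1/w$ restores synthesis, or at
least bounds the defect. If both functions are bounded, we again have a Riesz basis. It
turns out that no other condition on the distribution of $w$ helps.

\begin{theorem}\label{T2}
Let $w_*$ be an admissible weight such that $w_*\notin L^\infty$ or $1/w_*\notin L^\infty$.
Then there exist a weight $w$ equimeasurable with $w_*$ and a set $S\subset\ZZ$ such that
$d(w,S)=\infty$.
\end{theorem}

For instance, the defect may be infinite when $w\le1$ and $\exp\exp(1/w)\in L^1$.

Abstract systems without hereditary completeness have been known for a long time, see
Markus \cite{M}. Baranov, Belov, and Borichev found such examples among nonharmonic
exponentials on an interval \cite{BBB1} and among Gaussian Gabor systems \cite{BBB2}. In these
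two settings the space is fixed, the frequencies are chosen, and the defect never exceeds
one. In our problem the frequencies are fixed, and Theorem~\ref{T2} shows that there is no
bound of this kind. For recent results on completeness and minimality of weighted exponentials,
and further references, see \cite{AS}.

We give two applications. In de Branges--Rovnyak spaces $\mathcal H(b)$ with dense polynomials,
the partial sums of Taylor series and their Ces\`aro and Abel means may diverge \cite{EF},
and so may the Borel and the logarithmic means \cite{MPR2}. Mashreghi, Paris\'e, and Ransford
\cite{MPR1} designed a special Hilbert space of analytic functions with dense polynomials in which some
function lies outside the closed span of its Taylor partial sums. Corollary~\ref{Hb} shows that
this happens in a space $\mathcal H(b)$, which excludes all methods at once.
Corollary~\ref{pred} shows that the duality formula for prediction errors, which
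underlies the method of \cite{N,CMP}, is not valid for general index sets.

Our starting point is the construction in \cite[Section 3]{BBB2}. There, two
annihilating vectors are obtained from one and the same function by adding lacunary series
of peaks, so that their pairing stays away from zero, and the system is built from one of
these vectors. We follow this plan, with the constant $1$ in place of the $\sigma$-function
and the weight in place of the generating function. Since we cannot move the frequencies,
the orthogonality relations need another source. We use a point mass which is halved at
each step, while the value of the second function at that point is doubled. For
Theorem~\ref{T2} we replace halving by a device based on quadratic Gauss sums. It shrinks
the support arbitrarily at a bounded cost in $L^2$. Products of rapidly dilated functions, which
we use to iterate this device, are a classical tool; see, for example, \cite{LO}.

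We do not describe all weights satisfying \eqref{HC}. By Theorem~\ref{T2}, such a description has to
take into account where the extreme values of $w$ are located.

\subsection*{Organization of the paper.}
Section~\ref{s2} restates Theorems~\ref{T1} and \ref{T2} in terms of functions with disjoint spectra, as
Theorems~\ref{t1} and \ref{t2}. These are proved in Sections~\ref{s3} and \ref{s4}, and each proof is followed
by an application.

\subsection*{Notations.}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the variables involved. The Lebesgue
measure of $E$ is $|E|$, the norm of the unweighted space $L^p(\TT)$ is $\|\cdot\|_p$, and $\Span$ is the closed linear span.
Furthermore, $\spec f=\{n:\widehat f(n)\ne0\}$, $S^c=\ZZ\setminus S$, and $\ZZ_+=\{0,1,2,\dots\}$. A modulus of continuity is a continuous
nondecreasing function on $[0,\infty)$ vanishing only at $0$.

\section{Duality and functions with disjoint spectra}\label{s2}

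Let $w$ be admissible. The spaces $L^2(w)$ and $L^2(1/w)$ are dual with respect to the
unweighted pairing
$$
\langle f,g\rangle=\int_\TT f(x)\overline{g(x)}\,dx.
$$
Put $L^2_S(w)=\{f\in L^2(w):\spec f\subset S\}$, and let $P_S(w)$ be the closed span of
$\{e_n\}_{n\in S}$ in $L^2(w)$.

\begin{lemma}\label{dual}
The defect $d(w,S)$ equals the rank of the form $\langle\cdot,\cdot\rangle$ on
$L^2_S(w)\times L^2_{S^c}(1/w)$. In particular, $d(w,S)=d(1/w,S^c)$.
\end{lemma}

\begin{proof}
The orthogonal complement of the mixed system is $L^2_S(w)\ominus P_S(w)$. The annihilator
of $P_S(w)$ is $L^2_{S^c}(1/w)$. Hence a function $f\in L^2_S(w)$ annihilates
$L^2_{S^c}(1/w)$ if and only if $f\in P_S(w)$.
\end{proof}

So we are looking for functions which have disjoint spectra and an integrable product, but are not
orthogonal. We prove the following more precise forms of our results.

\begin{theorem}\label{t1}
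Let $\omega$ be as in Theorem~\ref{T1}. There exist an admissible weight $w$ with one zero and with the
regularity stated there, a set $\Lambda\subset\ZZ_+$ which is lacunary in the sense of Hadamard, and functions $F$, $g$ such that
$$
Fw\in L^\infty,\quad g\in\bigcap_{p<\infty}L^p(1/w),\quad
\spec F\subset\Lambda^c,\quad\spec g=\Lambda,\quad\langle F,g\rangle\ne0.
$$
\end{theorem}

\begin{theorem}\label{t2}
Let $w_*$ be admissible and let $1/w_*\notin L^\infty$. There exist a weight $w$
equimeasurable with $w_*$, a set $S\subset\ZZ_+$, and functions $X_j\in L^2_S(w)$,
$Y_j\in L^2_{S^c}(1/w)$, $j\in\ZZ$, such that the matrix $(\langle X_j,Y_l\rangle)_{j,l\in\ZZ}$
has infinite rank.
\end{theorem}

In Theorem~\ref{t1} we have $|F|^2w\lesssim1/w$, so $F\in L^2(w)$, and Lemma~\ref{dual} gives
Theorem~\ref{T1}. Note that $F$ defines a bounded functional even on $L^1(1/w)$. Thus $g$ cannot be
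approximated by polynomials with spectrum in $\Lambda$ in any of the spaces $L^p(1/w)$,
$1\le p<\infty$. Theorem~\ref{T2} follows from Lemma~\ref{dual} and Theorem~\ref{t2}, applied to
$w_*$ or to $1/w_*$.

To separate different scales we use Fej\'er's lemma: if $\varphi\in L^1(\TT)$ and $\psi\in C(\TT)$, then
\begin{equation}\label{fej}
\lim_{N\to\infty}\int_\TT\varphi(x)\psi(Nx)\,dx=\int_\TT\varphi\cdot\int_\TT\psi.
\end{equation}
For trigonometric polynomials $\psi$ this is the Riemann--Lebesgue lemma, and the general case follows
by uniform approximation.

\section{Proof of Theorem~\ref{t1}}\label{s3}

\subsection{Construction}
We identify $\TT$ with $[-1/2,1/2]$. Put $L_k=4^{k(k+1)}$. The integers $n_1\ge2$ and
$n_{k+1}\ge3^{L_k}n_k$ will be fixed in Claim~\ref{choice}. For $k\ge1$ set
$$
\alpha_k=\frac1{2n_k},\qquad J_k=\Bigl[\frac{\alpha_k}2,\frac{3\alpha_k}2\Bigr],\qquad
s_k=\frac{2\omega(2\alpha_k)}{\alpha_k},
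$$
and define
$$
w_0(x)=\omega(|x|),\qquad w_k(x)=s_k(|x-\alpha_k|+\varepsilon_k),\qquad w=\inf_{k\ge0}w_k.
$$
Here $\varepsilon_k>0$ is determined by the equation
$$
\int_{J_k}\frac{dx}{w_k(x)}=\frac2{s_k}\log\Bigl(1+\frac{\alpha_k}{2\varepsilon_k}\Bigr)=2^{-k}.
$$
Put
$$
\rho_0=\frac1{w_0},\qquad\rho_k=\frac{\mathbf 1_{J_k}}{w_k},\quad k\ge1,\qquad\mu=\sum_{k\ge1}\rho_k.
$$
Then $\int_\TT\mu=1$. For $k\ge0$ let $\sigma_k$ be the probability measure proportional to
$\rho_k(x)\,dx$; for $k=0$ it exists by \eqref{om}.

Next, let
$$
B_k=\{3^jn_k:0\le j<L_k\},\qquad\Lambda=\{0\}\cup\bigcup_{k\ge1}B_k,\qquad
v_k=\frac1{L_k}\sum_{n\in B_k}e_n.
$$
The ratio of consecutive positive elements of $\Lambda$ is at least $3$. Our two functions are
\begin{equation}\label{Fg}
F=1-\mu+\sum_{n\in\Lambda\setminus\{0\}}\widehat\mu(n)e_n,\qquad
g=1+\sum_{k\ge1}2^{k-1}v_k.
\end{equation}
Since $\|v_k\|_2=L_k^{-1/2}$, the second series converges in $L^2$ and almost everywhere, and
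$\spec g=\Lambda$. Its partial sums $g_k=1+\sum_{j\le k}2^{j-1}v_j$ satisfy $g_k(0)=2^k$.

\subsection{Four properties}
The theorem will be proved once we know that
\begin{itemize}
\item[(1)] $w$ is admissible, vanishes only at $0$, has modulus of continuity $O(\omega)$, and belongs to $A_p$ for $p>2$;
\item[(2)] $F$ is well defined, $Fw\in L^\infty$, and $\widehat F=0$ on $\Lambda$;
\item[(3)] $g\in L^p(1/w)$ for every $p<\infty$;
\item[(4)] $\langle F,g\rangle\ne0$.
\end{itemize}

\subsection{Estimates}
By concavity, $\omega(t)/t$ does not increase. Let $x\notin J_k$. If $|x|\le2\alpha_k$, then
$w_k(x)\ge s_k\alpha_k/2\ge\omega(|x|)$. If $|x|>2\alpha_k$, then
$w_k(x)\ge s_k|x|/2\ge\omega(|x|)$. Thus $w_k\ge w_0$ outside $J_k$. The intervals $J_k$
are disjoint, and hence
\begin{equation}\label{inv}
1/w=\max(\rho_0,\mu).
\end{equation}

\begin{claim}\label{conc}
Fix $k\ge1$. For every continuous function $\varphi$ on $[-1/2,1/2]$,
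$$
\int\varphi\Bigl(\frac{x-\alpha_k}{\alpha_k}\Bigr)\,d\sigma_k(x)\to\varphi(0),\qquad n_k\to\infty.
$$
\end{claim}

\begin{proof}
By \eqref{om}, $t/\omega(t)\le\int_0^tds/\omega(s)\to0$ as $t\to0$. Therefore $s_k\to\infty$
as $n_k\to\infty$, and for every $t\in(0,1/2)$,
$$
\sigma_k\{x:|x-\alpha_k|\ge t\alpha_k\}\le\frac{2^{k+1}}{s_k}\log\frac1{2t}\to0.\qedhere
$$
\end{proof}

After $k$ steps, the part of $\mu$ which is not yet constructed acts as a mass at the origin.
Accordingly, we consider the probability measures
$$
\mu_k=(\rho_1+\dots+\rho_k)\,dx+2^{-k}\delta_0,\qquad k\ge0,
$$
where $\delta_0$ is the Dirac measure.

\begin{claim}\label{choice}
The integers $n_k$ can be chosen so that for every $k\ge1$
\begin{gather}
\|v_k\|_{L^{k+1}(\sigma_j)}\le2\cdot4^{-k},\qquad0\le j<k,\label{a1}\\
\|g_k\|_{L^{k+1}(\sigma_k)}\le1/10,\label{a2}\\
\sum_{n\in B_1\cup\dots\cup B_k}|\widehat\mu_k(n)|<1/10.\label{a3}
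\end{gather}
\end{claim}

\begin{proof}
Suppose that $n_1,\dots,n_{k-1}$ are chosen, and let $n_k\to\infty$.

We have $v_k(x)=v(n_kx)$, where $v=L_k^{-1}\sum_{0\le j<L_k}e_{3^j}$ does not depend on $n_k$. Since
$|v|\le1$, we get $\int|v|^{k+1}\le\int|v|^2=4^{-k(k+1)}$. So \eqref{a1} holds for large $n_k$ by
\eqref{fej}.

Write $x\in J_k$ as $x=\alpha_k(1+y)$. For $n=3^jn_k\in B_k$ we have
\begin{equation}\label{odd}
e_n(x)=-\exp(\pi i3^jy).
\end{equation}
Thus $v_k$ is a fixed continuous function of $y$, equal to $-1$ at $y=0$. Also,
$g_{k-1}\to g_{k-1}(0)=2^{k-1}$ uniformly on $J_k$. Since $g_k=g_{k-1}+2^{k-1}v_k$,
Claim~\ref{conc} shows that the norm in \eqref{a2} tends to zero.

If $n\in B_1\cup\dots\cup B_{k-1}$, then $e_n\to1$ uniformly on $J_k$, and
$$
\widehat\mu_k(n)-\widehat\mu_{k-1}(n)=\widehat\rho_k(n)-2^{-k}\to0.
$$
If $n=3^jn_k$ with fixed $j<L_k$, then $\widehat\rho_m(n)\to0$ for $m<k$ by the Riemann--Lebesgue lemma, while
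$\widehat\rho_k(n)\to-2^{-k}$ by \eqref{odd} and Claim~\ref{conc}. This cancels the contribution of the
point mass, so $\widehat\mu_k(n)\to0$. Hence the sum in \eqref{a3} tends to the corresponding sum
for $k-1$ (which is empty if $k=1$), and the strict inequality is preserved.
\end{proof}

\subsection{Proof of properties (1)--(4)}

\subsection*{(1)}
By \eqref{inv}, $1/w\in L^1$, and $w$ is bounded and vanishes only at $0$. If $x,y\in J_k$, then
$s_k|x-y|\le4\omega(|x-y|)$, and so $|w(x)-w(y)|\le4\omega(|x-y|)$. Outside the interiors of the $J_k$
we have $w=w_0$, and $w_0$ has modulus of continuity at most $\omega$. Splitting an arbitrary arc into
at most three pieces at endpoints of the $J_k$, we get $|w(x)-w(y)|\le9\omega(|x-y|)$.

Let $p>2$ and $r=1/(p-1)<1$. Since $w$ is bounded and is bounded below away from $0$, it suffices
to show that for intervals $I\subset[-1/2,1/2]$,
\begin{equation}\label{Ap}
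\frac1{|I|}\int_Iw^{-r}\lesssim\bigl(\sup_Iw\bigr)^{-r}.
\end{equation}
Each $w_k$, $k\ge0$, has the form $\theta(|x-c|)$, where $\theta\ge0$ is concave and nondecreasing. If
$R=\max_I|x-c|$, then $\theta(|x-c|)\ge\theta(R)|x-c|/R$ on $I$. Therefore every $w_k$ satisfies
\eqref{Ap} with a constant depending only on $r$.

If $|I|\le\dist(I,0)$, then $I$ meets at most one of the $J_k$. So $w$ is the minimum of two of the functions
$w_k$ on $I$, and \eqref{Ap} follows. Otherwise $I\subset[-2|I|,2|I|]$, and $\sup_Iw\le2\omega(|I|)$.
If $J_k$ meets $I$, then $\alpha_k\le4|I|$ and $s_k\gtrsim\omega(|I|)/|I|$. Hence
$$
\int_Iw^{-r}\lesssim\int_Iw_0^{-r}+\sum_{\alpha_k\le4|I|}s_k^{-r}\alpha_k^{1-r}
\lesssim|I|\,\omega(|I|)^{-r},
$$
which gives \eqref{Ap} again.

\subsection*{(2)}
The measures $\mu_k$ converge to $\mu\,dx$ in variation. By \eqref{a3},
\begin{equation}\label{l1}
\sum_{n\in\Lambda\setminus\{0\}}|\widehat\mu(n)|\le1/10.
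\end{equation}
Thus the first series in \eqref{Fg} converges absolutely, and $|F|\le2+\mu\lesssim1/w$. Since
$\widehat\mu(0)=1$, we have $\widehat F=0$ on $\Lambda$.

\subsection*{(3)}
By \eqref{a1}, $g\in L^p(\sigma_j)$ for all $j\ge0$ and $p<\infty$. Moreover, \eqref{a1} and \eqref{a2} give
\begin{equation}\label{gj}
\|g\|_{L^{j+1}(\sigma_j)}\le\frac1{10}+\sum_{k>j}2^{k-1}\cdot2\cdot4^{-k}=\frac1{10}+2^{-j},\qquad j\ge1.
\end{equation}
Hence $\int|g|^p\rho_j\le2^{-j}$ for $j\ge p$, and it remains to use \eqref{inv}.

\subsection*{(4)}
We have
$$
\langle F,g\rangle=1-\langle\mu,g\rangle+\sum_{n\in\Lambda\setminus\{0\}}\widehat\mu(n)\overline{\widehat g(n)}.
$$
By \eqref{gj}, $|\langle\mu,g\rangle|\le\sum_{j\ge1}2^{-j}(\frac1{10}+2^{-j})=\frac1{10}+\frac13$. Since
$|\widehat g(n)|\le1$, the last sum is at most $\frac1{10}$ in modulus by \eqref{l1}. Thus
$|\langle F,g\rangle|\ge7/15$.\hfill\qed
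\bigskip

We turn to prediction theory. For $S\subset\ZZ\setminus\{0\}$, the error of the best linear prediction of
a stationary sequence at time $0$ from its values on $S$ is
$$
\mathcal E(w,S)=\dist_{L^2(w)}(1,P_S(w)).
$$
The duality formula reads $\mathcal E(w,S_1)\,\mathcal E(1/w,S_2)=1$, where
$\ZZ\setminus\{0\}$ is the disjoint union of $S_1$ and $S_2$.

\begin{corollary}\label{pred}
For the weight of Theorem~\ref{T1} there is a partition $\ZZ\setminus\{0\}=S_1\cup S_2$ such that
$\mathcal E(w,S_1)\,\mathcal E(1/w,S_2)>1$.
\end{corollary}

\begin{proof}
Take $S$ and a nonzero $\varphi\in L^2_S(w)\ominus P_S(w)$. Multiplying $\varphi$ by an exponential
and translating $S$, we may assume that $\widehat\varphi(0)\ne0$. Put $S_1=S\setminus\{0\}$, $S_2=S^c$.
The functional $f\mapsto\widehat f(0)$ does not vanish at $\varphi$, so its norm on $L^2_S(w)$ is strictly larger than
its norm on $P_S(w)$. The latter norm is $1/\mathcal E(w,S_1)$. The former is $\mathcal E(1/w,S_2)$, because
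the annihilator of $L^2_S(w)$ is $P_{S_2}(1/w)$.
\end{proof}

\section{Proof of Theorem~\ref{t2}}\label{s4}

The next lemma replaces the halving of the point mass. Its main feature is that the constant
$C$ does not depend on $\delta$.

\begin{lemma}\label{block}
For all $\varepsilon,\tau\in(0,1)$ there is $C=C(\varepsilon,\tau)\ge1$ with the following property. For
every $\delta>0$ there exist $K,K^*\in C^\infty(\TT)$ with disjoint supports and a trigonometric
polynomial $V$ such that
\begin{itemize}
\item[(i)] $\|K\|_2\le C$, $\|K^*\|_2\le C$, and $|\supp K^*|\le\delta$;
\item[(ii)] $\widehat V(0)=0$, $\|V\|_2\le\varepsilon$, and $|1-V|\le\delta$ on $\supp K$;
\item[(iii)] the function $u=K+K^*$ satisfies $\widehat u(0)=1$, $\widehat u=0$ on $\spec V$, and
$\sum_{n<0}|\widehat u(n)|^2\le\tau^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\lambda=\varepsilon^2/100$. Fix $\psi\in C^\infty(\RR)$ supported in $[-2\lambda,2\lambda]$, with
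$0\le\psi\le1$ and $\psi=1$ on $[-\lambda,\lambda]$. Define $\beta$ through its Fourier transform
$\widehat\beta(\xi)=\int_\RR\beta(t)e^{-2\pi it\xi}\,dt$ by
$$
\widehat\beta(\xi)=\frac{\sinh(M\sqrt\xi)}{M\sqrt\xi}\prod_{k\ge1}\frac{\sin(ck^{-4/3}\xi)}{ck^{-4/3}\xi},
\qquad c\sum_{k\ge1}k^{-4/3}=2\pi\lambda.
$$
The infinite product is of exponential type at most $2\pi\lambda$ and is $O(\exp(-c_1|\xi|^{3/4}))$ on $\RR$ for some $c_1>0$. The first
factor is entire of order $1/2$. By the Paley--Wiener theorem, $\beta$ is smooth and supported
in $[-\lambda,\lambda]$, and $\widehat\beta(0)=1$. For $\xi<0$ the first factor is bounded by $1$ and tends to zero as
$M\to\infty$. So we can fix $M$ such that
\begin{equation}\label{beta}
\sum_{m\ge1}|\widehat\beta(-m)|^2+4\int_{-\infty}^0|\widehat\beta(\xi)|^2\,d\xi<\tau^2.
\end{equation}
Put $C=\max(1,3\|\beta\|_{L^2(\RR)})$.

Let $q\equiv1\pmod4$ be a large prime, let $\chi$ be the Legendre symbol modulo $q$, and let $\kappa$
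be the indicator function of $q\ZZ$. For a $q$-periodic sequence $a$ put
$\widetilde a(n)=q^{-1}\sum_{j=0}^{q-1}a(j)e^{-2\pi ijn/q}$. Gauss's formula states that
$\widetilde\chi=q^{-1/2}\chi$. Define
$$
a=\frac{1+\chi-\sqrt q\,\kappa}{1-q^{-1/2}},\qquad
b=\frac{\chi+\sqrt q\,\kappa-q^{-1/2}}{1-q^{-1/2}}.
$$
Then $a(j)=0$ if $\chi(j)=-1$, and $b(j)=1$ if $\chi(j)=1$. Furthermore,
$$
\widetilde a(n)=\begin{cases}1,&\chi(n)=0,\\0,&\chi(n)=1,\\-\frac2{\sqrt q-1},&\chi(n)=-1,\end{cases}
\qquad
\widetilde b(n)=\begin{cases}\frac2{\sqrt q-1},&\chi(n)=1,\\0,&\chi(n)\ne1.\end{cases}
$$
By Parseval's identity, the means of $|a|^2$ and $|b|^2$ over a period do not exceed
$1+2(\sqrt q+1)/(\sqrt q-1)\le9$.

Consider the $1$-periodic functions
$$
u(x)=\sum_{j\in\ZZ}a(j)\beta(qx-j),\qquad U(x)=\sum_{j\in\ZZ}b(j)\psi(qx-j).
$$
In each sum the terms have disjoint supports. Hence $\|u\|_2\le C$ and
$\|U\|_2^2\le36\lambda\le\varepsilon^2$. Also,
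$$
\widehat u(n)=\widetilde a(n)\widehat\beta(n/q),\qquad\widehat U(n)=\widetilde b(n)\widehat\psi(n/q).
$$
Thus $\widehat u(0)=1$, $\widehat U(0)=0$, and the spectra of $u$ and $U$ are disjoint. Next,
$$
\sum_{n<0}|\widehat u(n)|^2\le\sum_{m\ge1}|\widehat\beta(-m)|^2+\frac4{(\sqrt q-1)^2}\sum_{n<0}|\widehat\beta(n/q)|^2.
$$
As $q\to\infty$, the right hand side tends to the left hand side of \eqref{beta}, so it is less than $\tau^2$ for large $q$.

Let $K$ and $K^*$ be the parts of the sum defining $u$ with $\chi(j)=1$ and with $\chi(j)=0$, respectively. Then
$u=K+K^*$, $U=1$ on $\supp K$, and $|\supp K^*|\le1/q\le\delta$ for large $q$. Finally, let $V$ be a Fej\'er mean of $U$ with
$\|V-U\|_\infty\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
We first construct the functions, and then place the values of $w_*$ according to their size.

\subsection*{Step 1.}
We begin with the parameters. Put $H_0=1$ and, for $k\ge1$,
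$$
\tau_k=2^{-k}/H_{k-1},\qquad H_k=2C(2^{-k-1},\tau_k)H_{k-1}.
$$
Since $1/w_*\notin L^\infty$, we can find positive numbers $\eta_k\le(2^kH_k)^{-2}$ with $\eta_{k+1}\le\eta_k/2$ such that the
disjoint sets
$$
Q_k=\{x:\eta_k/2<w_*(x)\le\eta_k\}
$$
have positive measure. Set $\delta_k=\min(\eta_{k+1},|Q_{k+1}|)$. Let $K_k$, $K_k^*$, $u_k$, $V_k$ be given by
Lemma~\ref{block} with $\varepsilon=2^{-k-1}$, $\tau=\tau_k$, $\delta=\delta_k$.

\subsection*{Step 2.}
Put $F_0=h_0=g_0=1$. For integers $N_1<N_2<\dots$ define
\begin{gather*}
f_k(x)=h_{k-1}(x)K_k(N_kx),\qquad h_k(x)=h_{k-1}(x)K_k^*(N_kx),\\
F_k=f_1+\dots+f_k+h_k,\qquad g_k(x)=g_{k-1}(x)\bigl(1-V_k(N_kx)\bigr).
\end{gather*}
All these functions are smooth, the $g_k$ are trigonometric polynomials, and
$$
D_k(x):=F_k(x)-F_{k-1}(x)=h_{k-1}(x)\bigl(u_k(N_kx)-1\bigr).
$$
The function $f_k$ is supported in the set
$$
E_k=\supp h_{k-1}\cap\{x:N_kx\in\supp K_k\}.
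$$
These sets are pairwise disjoint, and $|E_{k+1}|\le|\supp h_k|\le\delta_k$. Put
$\nu_k(m)=\langle e_mF_k,g_k\rangle$, $m\in\ZZ$.

We choose inductively integers $T_k$, $R_k=kT_k$, and $N_k$, and set
$$
\Omega_k=\{mN_k+n:m\in\spec V_k,\ |n|\le R_k\}.
$$
At step $k$ we first take $T_k>T_{k-1}$ (where $T_0=0$) so large that
\begin{gather}
|\nu_{k-1}(m)|\le2^{-k},\qquad|m|\ge T_k,\label{b1}\\
\spec g_{k-1}\cup\Omega_1\cup\dots\cup\Omega_{k-1}\subset[-R_k+k,R_k-k],\label{b2}\\
\|h_{k-1}-p_k\|_2\,\|u_k-1\|_\infty\le2^{-k},\label{b3}
\end{gather}
where $p_k$ is the partial sum of order $R_k$ of the Fourier series of $h_{k-1}$. Then we take $N_k>6R_k$ so large that
\begin{gather}
\|f_k\|_2\le H_k,\qquad\|h_k\|_2\le H_k,\label{c1}\\
\|g_k-g_{k-1}\|_{L^2(E)}\le2^{-k}\|g_{k-1}\|_{L^2(E)},\qquad E=\TT,E_1,\dots,E_{k-1},\label{c2}\\
|\nu_k(m)-\nu_{k-1}(m)|\le2^{-k-2},\qquad|m|\le R_k,\label{c3}\\
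\sum_{|n|\ge N_k/2}|\widehat D_{k-1}(n)|^2\le4^{-(k-1)}\qquad(\text{if }k\ge2).\label{c4}
\end{gather}
Inequalities \eqref{c1} and \eqref{c2} hold for large $N_k$ by \eqref{fej} and Lemma~\ref{block}, and \eqref{c4} is
clear. To get \eqref{c3}, write
$$
(F_k\overline{g_k})(x)=(F_{k-1}\overline{g_{k-1}})(x)\,\varphi_1(N_kx)+(h_{k-1}\overline{g_{k-1}})(x)\,\varphi_2(N_kx),
$$
where $\varphi_1=1-\overline{V_k}$ and $\varphi_2=(u_k-1)(1-\overline{V_k})$. By (ii) and (iii), $\int\varphi_1=1$ and
$\int\varphi_2=0$. So \eqref{fej} gives $\nu_k(m)\to\nu_{k-1}(m)$ as $N_k\to\infty$.

\subsection*{Step 3.}
Now we pass to the limit. By \eqref{c1}, both $\|h_k\|_1$ and $\|f_{k+1}\|_1$ are at most
$H_{k+1}\sqrt{\delta_k}\le2^{-k-1}$. Hence $F_k$ converges in $L^1$ to $f=\sum_{k\ge1}f_k$. Since
$\prod_{k\ge1}(1+2^{-k})<3$, it follows from \eqref{c2} that $\|g_k\|_2\le3$ and that $g_k$ converges in $L^2$ to a
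function $g$. On $E_k$ we have $|g_k|\le\delta_k|g_{k-1}|$ by (ii). Using \eqref{c2} once more, we obtain
\begin{equation}\label{Ek}
\|f\|_{L^2(E_k)}\le H_k,\qquad\|g\|_{L^2(E_k)}\le3\|g_k\|_{L^2(E_k)}\le9\delta_k.
\end{equation}
Since $H_{k+1}\ge2H_k\ge4$, we have $H_k\delta_k\le4^{-k-1}/8$, and therefore
\begin{equation}\label{fg}
\int_\TT|fg|\le9\sum_{k\ge1}H_k\delta_k<\frac14.
\end{equation}

By \eqref{c3}, the limit $\nu(m)=\lim_k\nu_k(m)$ exists, and $|\nu(m)-\nu_{k-1}(m)|\le2^{-k-1}$ for $|m|\le R_k$.
Together with $\nu_0(0)=1$ and \eqref{b1}, this yields
\begin{equation}\label{nu}
|\nu(0)-1|\le\tfrac14,\qquad\qquad|\nu(m)|\le2^{1-k},\quad T_k\le|m|\le kT_k.
\end{equation}

\subsection*{Step 4.}
Put
$$
\Omega=\{n:n<0\}\cup\bigcup_{k\ge1}\Omega_k,\qquad S=\ZZ\setminus\Omega\subset\ZZ_+.
$$
We claim that
\begin{equation}\label{key}
\Bigl(\sum_{n\in\Omega}|\widehat D_k(n-j)|^2\Bigr)^{1/2}\le3\cdot2^{-k},\qquad|j|\le k.
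\end{equation}
Since $0\notin\spec V_i$, the sets $\Omega_i-j$ with $i>k$ lie in $\{|n|\ge N_{k+1}/2\}$. By \eqref{c4}, together they
contribute at most $2^{-k}$. By \eqref{b2}, the rest of $\Omega-j$ is contained in
$$
\Theta=(-\infty,R_k]\cup\bigcup_{m\in\spec V_k}[mN_k-2R_k,mN_k+2R_k].
$$
By \eqref{b3}, $D_k$ differs by at most $2^{-k}$ in $L^2$ from the orthogonal sum
$$
\sum_{m\ne0}\widehat u_k(m)\,e_{mN_k}\,p_k.
$$
Here the terms with $m\in\spec V_k$ vanish. The other terms with $m>0$ have no spectrum in $\Theta$, because $N_k>6R_k$. The sum of the terms with
$m<0$ has norm at most $\tau_k\|p_k\|_2\le\tau_kH_{k-1}=2^{-k}$. This proves \eqref{key}.

Consequently, for every $j\in\ZZ$ the Fourier coefficients of $e_jF_k$ converge to those of $e_jf$ in $\ell^2(\Omega)$, as well as
pointwise on $\ZZ$. Next, \eqref{b2} shows that $\spec\bigl(e_l(g_k-g_{k-1})\bigr)\subset\Omega_k$ for $k>|l|$. Thus the spectra of $e_lg$ and of all the
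$e_lg_k$ lie in the union of $\Omega$ and a finite set depending only on $l$. We may therefore pass to the limit in Parseval's identity for
$\langle e_jF_k,e_lg_k\rangle$, which gives
\begin{equation}\label{formal}
\sum_{n\in\ZZ}\widehat{e_jf}(n)\,\overline{\widehat{e_lg}(n)}=\nu(j-l).
\end{equation}

Define
\begin{align*}
X_j&=e_jf-r_j,&r_j&=\sum_{n\in\Omega}\widehat{e_jf}(n)e_n,\\
Y_l&=e_lg-t_l,&t_l&=\sum_{n\in S}\widehat{e_lg}(n)e_n.
\end{align*}
Then $r_j\in L^2$, $t_l$ is a trigonometric polynomial, $\spec X_j\subset S$, and $\spec Y_l\subset S^c$. The numbers
$\langle e_jf,t_l\rangle$ and $\langle r_j,Y_l\rangle$ are the parts of the sum \eqref{formal} over $S$ and over $\Omega$. Hence
$$
\langle X_j,Y_l\rangle=\gamma(j-l),\qquad\text{where}\quad\gamma(m)=\langle e_mf,g\rangle-\nu(m).
$$
By \eqref{fg} and \eqref{nu}, $|\gamma(0)|\ge1/2$. For fixed $m\ne0$ we have $\gamma(mT_k)\to0$ as $k\to\infty$, by \eqref{nu} and the
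Riemann--Lebesgue lemma. So, for every $d$, the matrices
$$
\bigl(\langle X_{jT_k},Y_{lT_k}\rangle\bigr)_{1\le j,l\le d}
$$
tend to $\gamma(0)$ times the identity as $k\to\infty$. Thus the matrix $(\langle X_j,Y_l\rangle)$ has infinite rank.

\subsection*{Step 5.}
It remains to find $w$. Put $E=\bigcup_{k\ge2}E_k$; then $|E|\le\sum_k\delta_k<1/2$. Choose $c_j>0$ so that
$$
G=|g|+\sum_{j\in\ZZ}c_j|r_j|\in L^2.
$$
Fix $M$ so large that the set $\{G\le M\}\setminus E$ has measure greater than $1/4$, while the set
$Q=\{w_*\notin[1/M,M]\}$ has measure less than $1/4$.

For $k\ge2$ we have $|E_k|\le\delta_{k-1}\le|Q_k|$, so there is $Q_k'\subset Q_k$ with $|Q_k'|=|E_k|$. Put
$Q'=Q\setminus\bigcup_{k\ge2}Q_k'$, and choose $E'\subset\{G\le M\}\setminus E$ with $|E'|=|Q'|$. Define $w$ on $E_k$ ($k\ge2$), on $E'$, and on the rest of
$\TT$ so that it has the same distribution as $w_*$ has on $Q_k'$, on $Q'$, and on the rest of $\TT$, respectively. This is possible since
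Lebesgue measure has no atoms. Then $w$ is equimeasurable with $w_*$, and
$$
\eta_k/2<w\le\eta_k\ \text{ on }E_k,\ k\ge2,\qquad1/M\le w\le M\ \text{ outside }E\cup E'.
$$

By \eqref{Ek},
$$
\int_E|f|^2w\le\sum_k\eta_kH_k^2<\infty,\qquad\int_E\frac{|g|^2}w\le162\sum_k\frac{\delta_k^2}{\eta_k}<\infty.
$$
Outside $E$ the function $f=f_1$ is bounded, so $f\in L^2(w)$. The functions $g$ and $r_j$ belong to $L^2$ and are bounded on $E'$, and $w\le1$ on $E$.
Hence $g\in L^2(1/w)$ and $r_j\in L^2(w)$. We conclude that $X_j\in L^2_S(w)$ and $Y_l\in L^2_{S^c}(1/w)$.
\end{proof}

The inclusion $S\subset\ZZ_+$ allows us to pass to de Branges--Rovnyak spaces. We identify $\TT$ with the unit circle. Let $P_+$ be the orthogonal
projection of $L^2$ onto the Hardy space $H^2$, and let $\mathcal T_\varphi h=P_+(\varphi h)$. Suppose that $b\in H^\infty$ and that $a$ is an
outer function with $|a|^2+|b|^2=1$ on $\TT$. By \cite[Chapter IV]{S}, a function $h\in H^2$ belongs to $\mathcal H(b)$ if and only if
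$\mathcal T_{\bar b}h=\mathcal T_{\bar a}h^+$ for a (unique) $h^+\in H^2$, and then
$$
\|h\|_{\mathcal H(b)}^2=\|h\|_2^2+\|h^+\|_2^2.
$$
Moreover, the polynomials form a dense subset of $\mathcal H(b)$.

\begin{corollary}\label{Hb}
There exist $a$, $b$ as above, with $1/a\in H^p$ for all $p<\infty$, and a function $h\in\mathcal H(b)$ such that
$$
h\notin\Span_{\mathcal H(b)}\{z^n:\widehat h(n)\ne0\}.
$$
In particular, $h$ is not a limit of linear combinations of its Taylor partial sums.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t2} to a weight $w_*\le1/2$ such that $1/w_*$ is unbounded and lies in every $L^p$, $p<\infty$. We get $w$, $S\subset\ZZ_+$,
$X\in L^2_S(w)$, and $Y\in L^2_{S^c}(1/w)$ with $\langle Y,X\rangle\ne0$. Let $a$, $b$ be outer functions with $|a|^2=w$ and $|b|^2=1-w$. Then $1/a\in H^p$ for $p<\infty$ and $1/b\in H^\infty$. Since
$X\in H^1$, we have $aX/b\in H^1\cap L^2=H^2$. Thus
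$$
\Phi(h)=\langle h^+,aX/b\rangle
$$
is a bounded linear functional on $\mathcal H(b)$.

Let $\varphi\in L^2(1/w)$ and $y=P_+(\varphi/\bar a)\in H^2$. Then $P_+\varphi=\mathcal T_{\bar a}y$. The operators $\mathcal T_{\bar a}$ and $\mathcal T_{\bar b}$ commute, so
$P_+\varphi\in\mathcal H(b)$ and $(P_+\varphi)^+=\mathcal T_{\bar b}y$. Hence
$$
\Phi(P_+\varphi)=\langle y,aX\rangle=\langle\varphi/\bar a,aX\rangle=\langle\varphi,X\rangle.
$$
Taking $\varphi=e_n$, we see that $\Phi(z^n)=0$ for $n\in\ZZ_+\setminus S$. The function $h=P_+Y$ has spectrum in $\ZZ_+\setminus S$, and
$\Phi(h)=\langle Y,X\rangle\ne0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} I.~Arefev, A.~V.~Semenov, \emph{Exactness of weighted exponential systems with a defect}, arXiv:2610.06114.

\bibitem{BBB1} A.~Baranov, Yu.~Belov, A.~Borichev, \emph{Hereditary completeness for systems of exponentials and reproducing kernels}, Adv. Math. \textbf{235} (2013), 525--554.

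\bibitem{BBB2} A.~Baranov, Yu.~Belov, A.~Borichev, \emph{Summability properties of Gabor expansions}, J. Funct. Anal. \textbf{274} (2018), 2532--2552.

\bibitem{CMP} R.~Cheng, A.~G.~Miamee, M.~Pourahmadi, \emph{Some extremal problems in $L^p(w)$}, Proc. Amer. Math. Soc. \textbf{126} (1998), 2333--2340.

\bibitem{EF} O.~El-Fallah, E.~Fricain, K.~Kellay, J.~Mashreghi, T.~Ransford, \emph{Constructive approximation in de Branges--Rovnyak spaces}, Constr. Approx. \textbf{44} (2016), 269--281.

\bibitem{HMW} R.~Hunt, B.~Muckenhoupt, R.~Wheeden, \emph{Weighted norm inequalities for the conjugate function and Hilbert transform}, Trans. Amer. Math. Soc. \textbf{176} (1973), 227--251.

\bibitem{K} A.~N.~Kolmogorov, \emph{Stationary sequences in Hilbert space}, Bull. Moscow State Univ. Math. \textbf{2} (1941), no.~6, 1--40.

\bibitem{LO} N.~Lev, A.~Olevskii, \emph{Wiener's `closure of translates' problem and Piatetski-Shapiro's phenomenon}, Ann. of Math. \textbf{174} (2011), 519--541.

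\bibitem{M} A.~S.~Markus, \emph{The problem of spectral synthesis for operators with point spectrum}, Math. USSR-Izv. \textbf{4} (1970), 670--696.

\bibitem{MPR1} J.~Mashreghi, P.-O.~Paris\'e, T.~Ransford, \emph{Failure of approximation of odd functions by odd polynomials}, Constr. Approx. \textbf{56} (2022), 35--43.

\bibitem{MPR2} J.~Mashreghi, P.-O.~Paris\'e, T.~Ransford, \emph{Power-series summability methods in de Branges--Rovnyak spaces}, Integral Equations Operator Theory \textbf{94} (2022), Paper No.~20.

\bibitem{Mu} B.~Muckenhoupt, \emph{Weighted norm inequalities for the Hardy maximal function}, Trans. Amer. Math. Soc. \textbf{165} (1972), 207--226.

\bibitem{N} T.~Nakazi, \emph{Two problems in prediction theory}, Studia Math. \textbf{78} (1984), 7--14.

\bibitem{R} M.~Rosenblum, \emph{Summability of Fourier series in $L^p(d\mu)$}, Trans. Amer. Math. Soc. \textbf{105} (1962), 32--42.

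\bibitem{S} D.~Sarason, \emph{Sub-Hardy Hilbert Spaces in the Unit Disk}, Wiley, New York, 1994.

\end{thebibliography}

\end{document}
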